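\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\renewcommand\P{{\mathbb P}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\cC{\mathcal{C}}
\newcommand\cG{\mathcal{G}}
\newcommand\cP{\mathcal{P}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\MP{\mathcal{M}}
\newcommand\tS{\widetilde{\mathcal{S}}_d}
\newcommand\tT{\widetilde{\mathcal{T}}_d}
\newcommand\eps{\varepsilon}
\newcommand\del{\partial}
\newcommand\inte{\operatorname{int}}

\begin{document}

\title{Critical heights and the asphericity of the shift locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cS_d$ be the space of monic, centered polynomials of degree $d$ whose critical points all escape to infinity. DeMarco and Pilgrim showed that generic fibers of the critical heights map are unions of tori, and that collapsing the components of the fibers produces, after projectivization, a simplicial complex $\P\cS\cT_d^*$ inside a contractible space. We show that $\cS_d$ itself has contractible universal cover in every degree; this was known for $d\le 4$. Its fundamental group is the centralizer of the dynamics in the braid group of a Cantor set. Every fiber of the critical heights map in $\cS_d$, generic or not, has aspherical and $\pi_1$-injective components, and $\P\cS\cT_d^*$ is the orbit space of a contractible complex of dimension $d-2$.
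\end{abstract}

\maketitle

\section{Introduction}

Since the work of Branner and Hubbard \cite{BH1,BH2}, the global topology of spaces of complex polynomials has been approached through the basin of infinity $X(f)$, the set of points with unbounded orbit under $f$. The approach works best in the {\em shift locus}, where $X(f)$ contains every critical point. There the Julia set $J(f)$ is a Cantor set carrying a full shift, but the parameter space has a large and complicated fundamental group \cite{BDK}. In this article we show that this group accounts for the whole homotopy type of the shift locus, and we identify the group.

Throughout, $d\ge2$. We write $\cP_d\simeq\C^{d-1}$ for the space of monic, centered polynomials of degree $d$ and $\cS_d\subset\cP_d$ for the shift locus. The moduli space $\MP_d$ is the quotient of $\cP_d$ under conjugation by $(d-1)$st roots of unity.

\subsection{Critical heights}
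Let $G_f(z)=\lim d^{-n}\log^+|f^n(z)|$. The {\em critical heights map} $\cG$ lists the values of $G_f$ at the critical points in decreasing order; it is continuous and proper. DeMarco and Pilgrim \cite{DP1} study the quotient $\cT_d^*$ of $\MP_d$ in which each component of a fiber of $\cG$ becomes a point. They prove that these components are tori over generic heights, and that the projectivization $\P\cT_d^*$ under stretching is compact and contractible. Its shift locus $\P\cS\cT_d^*$ is a locally finite simplicial complex, whose top simplices correspond to the structurally stable conjugacy classes. The space $\cT_d^*$ refines the space of trees of \cite{DM}; for later work on it, see \cite{DP3,HN}.

These results leave open the topology of the nongeneric fibers and of the space that the fibers form together. Our main theorem is a contractibility statement in which nothing is collapsed.

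\begin{theorem}\label{thm:aspherical}
For every $d\ge2$, the universal cover of the shift locus $\cS_d$ is contractible.
\end{theorem}

The closest earlier result is due to Calegari \cite{Ca1}. He proved that $\cS_3$ and $\cS_4$ are $K(\pi,1)$ spaces, using locally CAT(0) complexes, and suggested that the same holds in every degree. For $d=2$ the statement amounts to the connectedness of the Mandelbrot set.

\subsection{Monodromy}
Fix $f_0(z)=z^d+c$ in $\cS_d$, and put $K=J(f_0)$ and $\Omega=\C\setminus K$. The {\em Cantor braid group} consists of the homeomorphisms of $\Omega$ that are the identity near $\infty$, modulo homotopy relative to a neighborhood of $\infty$. Following the Julia set around a loop in $\cS_d$ gives an element of this group.

\begin{theorem}\label{thm:monodromy}
The monodromy maps $\pi_1(\cS_d,f_0)$ isomorphically onto the subgroup of the Cantor braid group that commutes with $f_0:\Omega\to\Omega$ up to homotopy relative to a neighborhood of $\infty$. The induced map to the mapping class group of $\C\setminus K$ is also injective.
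\end{theorem}

The question of injectivity is raised in \cite[\S\S2.8--2.9]{Ca2}, where it is observed that a positive answer makes $\pi_1(\cS_d)$ left-orderable.

\subsection{Nongeneric fibers}
The description of the generic fibers in \cite[Theorem 1.2]{DP1} has the following extension to all positive heights.

\begin{theorem}\label{thm:fibers}
Every connected component $Q$ of a fiber of $\cG$ in $\cS_d$ is a finite aspherical complex, and $\pi_1(Q)\to\pi_1(\cS_d)$ is injective.
\end{theorem}

When all the heights are equal, the fiber is the space of critical portraits, which is known to be a classifying space for the braid group on $d$ strands \cite{T+}; see also \cite{DMc}. Since generic fibers are closed manifolds of dimension $d-1$, and $\cS_d$ has the homotopy type of a $(d-1)$-complex \cite{Ca1}, it follows that $\pi_1(\cS_d)$ has cohomological dimension exactly $d-1$.

\subsection{Unfolding the simplicial complex}
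Let $\widehat\Pi_d$ be the orbifold fundamental group of the shift locus in $\MP_d$. It contains $\pi_1(\cS_d)$ with index $d-1$.

\begin{theorem}\label{thm:complex}
There is a contractible simplicial complex $\P\tT$ of dimension $d-2$ on which $\widehat\Pi_d$ acts simplicially, with quotient $\P\cS\cT_d^*$. The stabilizer of a point is the orbifold fundamental group of the corresponding component of a fiber of $\cG$.
\end{theorem}

The complex has an intrinsic description: its vertices are nested sequences of subsurfaces of $\Omega$, called chains below, and its simplices are sets of sequences that can be interleaved. All four theorems concern positive heights. We make no claim about fibers outside the shift locus.

\subsection{The method}
The level curves of $G_f$ filter the group $\pi_1X(f)$. We first show that the marked polynomials with a prescribed finite amount of this data form a contractible set (\S\ref{sec:realization}). Any family of filtrations can be contracted by intersecting it with translates of a fixed one. The intersections need not come from polynomials, but they do come from continuous self-maps of $\Omega$, and the preimages of a neighborhood of $\infty$ under such a map form a filtration that is again polynomial (\S\ref{sec:filling}). The polynomial hypothesis enters through the positivity of winding numbers, in \S\ref{subsec:exact}.

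Several of the ideas have precedents. Contraction by intersecting with translates appears in the study of the Kakimizu complex \cite{PS} and of lattices with a $\Z$-action \cite{Hae}, and it is close in spirit to Wagoner's contraction of the space of Markov partitions \cite{W}. Reading curve systems from the level sets of a family of maps is a technique of Hatcher; see \cite{Hat}. Basins are built from branched covers of planar pieces in \cite{DM,DP2,Ca1}.

\bigskip\section{Marked basins}

In this section we construct the covering space of $\cS_d$ that will turn out to be universal, and we record three standard tools. A weakly contractible space is understood to be nonempty, and $B$ always denotes a closed unit ball of some dimension $\ge1$.

\subsection{Levels}
For $f\in\cS_d$, the {\em level} of a point of $X(f)$ is the value of $u_f=\log_dG_f$, so that $u_f\circ f=u_f+1$. The levels of the critical points are the {\em critical levels}. A number $\tau$ is {\em regular} for $f$ if $\tau+\Z$ contains no critical level. The B\"ottcher coordinate $\phi_f$, tangent to the identity at $\infty$, is defined above the highest critical level. For $f_0$ we write $u_0$ and $\phi_0$.

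Let $\Delta$ be a closed disk bounded by a level curve of $u_0$ lying strictly between the critical point and the critical value. Then $f_0^{-1}(\Delta)$ consists of $d$ disjoint disks $\Delta_1,\dots,\Delta_d\subset\inte\Delta$, each mapped homeomorphically onto $\Delta$.

\subsection{Markings}
We base $\pi_1X(f)$ at the tail of the external ray of angle $0$. This tail is forward invariant, so $f$ induces an endomorphism $f_*$. A map between basins that preserves the tail has a preferred lift to the universal covers, which we denote by a tilde. Put $\Gamma=\pi_1\Omega$.

A {\em marking} of $f$ is an isomorphism $m:\Gamma\to\pi_1X(f)$ that satisfies $m\circ f_{0*}=f_*\circ m$ and is induced by a homeomorphism $\Omega\to X(f)$ equal to $\phi_f^{-1}\phi_0$ near $\infty$. Let $\tS$ be the set of marked polynomials $(f,m)$. Since $\Omega$ is aspherical, the markings of $f_0$ form exactly the subgroup in Theorem \ref{thm:monodromy}; we call it $\Pi_d$.

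For $f$ near $f_1\in\cS_d$, the Julia set and the B\"ottcher coordinate move holomorphically. By \cite{ST}, this motion extends to a continuous family of homeomorphisms $\chi_f:X(f_1)\to X(f)$. The maps $\chi_f^{-1}f\chi_f$ are homotopic to $f_1$ relative to a neighborhood of $\infty$, so $\chi_f$ identifies the markings of $f_1$ with those of $f$. The space $\cS_d$ is connected \cite{DP2}, \cite[\S2.3]{DP1}. Thus $\tS\to\cS_d$ is a covering space, not yet known to be connected, on whose fibers $\Pi_d$ acts simply transitively.

\begin{theorem}\label{thm:marked}
The space $\tS$ is contractible.
\end{theorem}

\subsection{Rigidity}\label{subsec:rigid}
Let $X\subset\C$ be a connected open set with compact complement. Suppose that $X$ contains sets $E_1,E_2,\dots$, each a finite union of disjoint unnested annuli of modulus at least $\eps>0$, with $E_{n+1}$ lying in the disks surrounded by $E_n$ and with these disks decreasing to $\C\setminus X$. Then $\C\setminus X$ is totally disconnected and has absolute area zero \cite[\S2.8]{McM}. Consequently, conformal embeddings $X\to\C$ and proper holomorphic maps $X\to X$ that fix the puncture $\infty$ extend holomorphically to $\C$. Every basin in the shift locus satisfies the hypothesis. See \cite[\S3.3]{DP2} for these statements.

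\subsection{Moving the critical orbits}\label{subsec:surgery}
A {\em periodic set} is a nonempty finite union $T$ of cosets of $\Z$ in $\R$. Given $T$ and $\tau_0\in T$, let
$$A=\{w\in\C:\ \tau_0\le\log_d\log|w|\le\tau_0+1\},$$
with level and argument as coordinates. Let $O_T$ be the open set of $f\in\cS_d$ whose critical levels are less than $\tau_0$ and not in $T$. For such $f$, the {\em position} of a critical point $c$ is the unique point of $A$ of the form $\phi_f(f^n(c))$.

The circles with level in $T$ cut $A$ into subannuli. For $0<\lambda\le1$, let $\rho_\lambda$ be the homeomorphism of $[0,1]$ that sends $1-\lambda/2$ to $\lambda/2$ and is linear on either side. We use two families of homeomorphisms $\eta_\lambda$ of $A$.
\begin{enumerate}
\item[(a)] Cut $A$ further along finitely many radial segments. View each resulting rectangle as the cone on its boundary with apex at its center, and apply $\rho_\lambda$ to the cone coordinate.
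\item[(b)] Choose a level inside each subannulus. View each radial segment across the subannulus as the cone on its endpoints with apex at that level, and apply $\rho_\lambda$ to the cone coordinate.
\end{enumerate}
In both cases $\eta_\lambda$ is quasiconformal and fixes the boundaries of the cones. It is the identity for $\lambda=1$, and it pushes interior points to the apex as $\lambda\to0$.

\begin{lemma}\label{lem:surgery}
For either family, there are maps $s_\lambda:O_T\to O_T$, jointly continuous in $(f,\lambda)$, such that $s_1$ is the identity and $s_\lambda$ moves the position of each critical point from $w$ to $\eta_\lambda(w)$.
\end{lemma}

\proof
Extend $\phi_f^{-1}\eta_\lambda\phi_f$ by the identity to a homeomorphism $\eta$ of $\C$. Define a Beltrami coefficient $\mu$ on $f^{-n}(\phi_f^{-1}A)$, $n\ge1$, by pulling back the dilatation of $\eta$ under $f^n$, and put $\mu=0$ elsewhere. Then $\mu$ is invariant under $\eta\circ f$. Let $\chi(z)=z+O(1/z)$ solve the Beltrami equation, and set $s_\lambda(f)=\chi\eta f\chi^{-1}$. This is a monic, centered polynomial with B\"ottcher coordinate $\phi_f\chi^{-1}$ above level $\tau_0$, so the positions move as claimed. The coefficient $\mu$ has locally uniformly bounded norm and varies continuously almost everywhere with $(f,\lambda)$. Hence $\chi$ varies continuously \cite{AB}.
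\qed

\subsection{Extending maps}

\begin{lemma}\label{lem:extend}
Let $B_1,\dots,B_r$ be subpolyhedra covering $B$, and let $U_1,\dots,U_r$ be subsets of a topological space. Suppose that $\bigcap_{i\in I}U_i$ is weakly contractible whenever $\bigcap_{i\in I}B_i\neq\emptyset$. Then there is a continuous map on $B$ sending each $B_i$ into $U_i$. Subject to these conditions, it can be prescribed on $\del B$.
\end{lemma}

\proof
Triangulate $B$ so that the $B_i$ are subcomplexes. Proceeding by dimension, extend over each simplex $\sigma$ with values in $\bigcap\{U_i:\sigma\subset B_i\}$.
\qed

\bigskip\section{Subsurfaces and chains}

In this section we describe the level curves of a marked polynomial in terms of subgroups of $\Gamma$.

\subsection{Geometric subgroups}
A {\em domain} is a set $S=\C\setminus\bigcup\inte D_i$, where the {\em holes} $D_i$ are finitely many disjoint closed Jordan disks, each meeting $K$, whose interiors cover $K$. The group $\pi_1S$ injects into $\Gamma$, and we call its image $\Gamma(S)$ a {\em geometric} subgroup. It is the stabilizer of the preferred lift $\widetilde S\subset\widetilde\Omega$. An element of $\Gamma(S)$ is {\em peripheral} if it preserves a boundary line of $\widetilde S$. A nontrivial element of $\Gamma$ preserves at most one line over $\del S$.

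For $n\ge0$, let $R_n$ be the group of the domain whose holes are the components of $f_0^{-n}(\Delta)$, and put $R_n=R_0$ for $n<0$. The group $R_0$ is generated by the loop around $\infty$ and lies in every geometric subgroup. The $R_n$ exhaust $\Gamma$, and $f_{0*}R_n\subset R_{n-1}$ for all $n$.

\begin{lemma}\label{lem:domains}
\begin{enumerate}
\item A domain is determined up to isotopy by its group. If $H\subsetneq H'$ are geometric, then $H'$ has more holes than $H$.
\item The intersection of two geometric subgroups is geometric.
\item There are a constant $\tau_*$ and smooth domains $S(H,\tau)$ with group $H$, defined for all geometric $H$ and all $\tau\in\R$, such that
$$S(H,\sigma)\subset\inte S(H',\tau)\quad\text{whenever }H\subset H'\text{ and }\sigma>\tau.$$
Moreover, $S(R_0,\tau)=\{u_0\ge\tau\}$ for $\tau\ge\tau_*$, and $S(R_n,\tau)$ contains $\C\setminus f_0^{-n}(\Delta)$ for $n\ge1$.
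\end{enumerate}
\end{lemma}

\proof
Give $\Omega$ a complete hyperbolic metric with a cusp at $\infty$, in which the curves $\del f_0^{-n}(\Delta)$, $n\ge1$, are geodesics and the compact surfaces between them are all isometric. A domain with one hole is isotopic to a cusp neighborhood and has group $R_0$. Any other domain, with group $H$, is isotopic to a domain $S(H)$ with geodesic boundary, and $\widetilde{S}(H)$ is the convex hull of the limit set of $H$. Thus $S(H)$ depends only on $H$ and increases with $H$. If $H\subset H'$, each hole of $S(H)$ contains a hole of $S(H')$. If it always contains just one, the two domains are isotopic. This proves (1).

For (2), we may assume that neither group is $R_0$. Let $S$ be the unbounded component of $S(H)\cap S(H')$. Each of its complementary disks contains a hole of $S(H)$ or $S(H')$, so $S$ is a domain. The set $\widetilde S(H)\cap\widetilde S(H')$ is convex, hence connected, so it equals $\widetilde S$. Its stabilizer is $H\cap H'$.

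For (3), fix a decreasing homeomorphism $\kappa:\R\to(0,1)$. For $H\ne R_0$, enlarge $S(H)$ by the fraction $\kappa(\tau)$ of the standard collar of each boundary geodesic. Choose $\tau_*$ so that $\{u_0\ge\tau_*-1\}$ lies in the standard cusp neighborhood and outside $\Delta$. Put $S(R_0,\tau)=\{u_0\ge\kappa'(\tau)\}$, where $\kappa':\R\to(\tau_*-1,\infty)$ is an increasing homeomorphism equal to the identity on $[\tau_*,\infty)$. The nesting follows because the collars of disjoint simple geodesics are disjoint from one another and from the cusp neighborhood.
\qed

\subsection{Exact pairs}\label{subsec:exact}
Orient all Jordan curves counterclockwise. For a Jordan curve $\gamma\subset\Omega$, let $K_\gamma$ be the part of $K$ that it encloses. By the argument principle, $f_0\circ\gamma$ winds $\#(f_0^{-1}(y)\cap K_\gamma)$ times around each $y\in K$. So for any map $F:\Omega\to\Omega$ homotopic to $f_0$, and any $\gamma$ with $K_\gamma\neq\emptyset$, we have:
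\begin{enumerate}
\item[(W1)] The loop $F\circ\gamma$ is essential in $\Omega$.
\item[(W2)] If $F\circ\gamma$ is homotopic to the $k$th power of a Jordan curve $\delta$, then $k\ge1$ and $f_0$ maps $K_\gamma$ onto $K_\delta$, exactly $k$-to-one.
\end{enumerate}

A pair $(H,H')$ of geometric subgroups is {\em exact} if $f_{0*}$ maps $H$ into $H'$ and maps peripheral elements of $H$ to peripheral elements of $H'$.

Every domain can be isotoped to have its holes in $\inte\Delta$. The same compression of $\C\setminus\Delta$ applies to nested pairs of domains and to isotopies. For such a domain $S$ with group $H$, put $H^*=\Gamma(f_0^{-1}S)$. The operation $H\mapsto H^*$ is therefore well defined and preserves inclusions, and $R_n^*=R_{n+1}$ for $n\ge0$.

\begin{lemma}\label{lem:pullback}
If $(H,H')$ is exact and $H\supset R_1$, then $H=(H')^*$.
\end{lemma}

\proof
Represent $H$ by a domain $S$ with holes in the interiors of the $\Delta_i$, and represent $H'$ by $S'$. For fixed $i$, the images under $f_0$ of the holes inside $\Delta_i$ are the holes of a domain $S^i$. By exactness and (W2), each curve of $\del S^i$ is homotopic to a curve of $\del S'$. All curves of $\del S'$ occur, since the holes of $S^i$ cover $K$. So every $S^i$ is isotopic to $S'$, and $H=(H')^*$.
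\qed

\subsection{Chains}
A {\em chain} of {\em phase} $t\in\R/\Z$ is a family $(H_\tau)_{\tau\in t+\Z}$ of geometric subgroups, decreasing in $\tau$, such that
\begin{itemize}
\item each pair $(H_\tau,H_{\tau+1})$ is exact,
\item $H_\tau=R_0$ for all large $\tau$, and
\item $H_\tau\supset R_1$ for some $\tau$.
\end{itemize}
If $H_\tau\supset R_1$, then Lemma \ref{lem:pullback} gives $H_{\tau-n}\supset R_{n+1}$ for all $n\ge0$. Hence the domains $S(H_\tau,\tau)$ exhaust $\Omega$.

Two chains are {\em compatible} if together they form a family decreasing in $\tau$; for equal phases this means that they are equal. A {\em system} is a nonempty finite union $\xi=(H_\tau)_{\tau\in T}$ of pairwise compatible chains. Its index set $T$ is periodic.

For $(f,m)\in\tS$ and $\tau\in\R$, define
$$H_\tau(f,m)=m^{-1}\big(\pi_1\{u_f>\tau\}\big).$$
For regular $\tau$, the complement of $\{u_f>\tau\}$ is a finite union of disjoint disks, each meeting $J(f)$, and $f$ maps their boundaries to the boundaries of the disks at level $\tau+1$. So the groups of phase $\tau$ form a chain. This chain stays constant as $(f,m)$ moves, as long as $\tau$ stays regular. For arbitrary $\tau$, the groups of phase $\tau$ agree with those of phase $\tau+\eps$ for small $\eps>0$, so they too form a chain.

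For a system $\xi$, let $U(\xi)$ be the open set of $(f,m)$ such that every $\tau\in T$ is regular for $f$ and $H_\tau(f,m)=H_\tau$.

\subsection{Continuous maps that respect a filtration}
The next lemma applies also to families that are not exact.

\begin{lemma}\label{lem:maps}
Let $\tau_0\ge\tau_*$, and let $T\subset\R$ be closed and discrete, with $T+1\subset T$. Let $(H_\tau)_{\tau\in T}$ be a decreasing family of geometric subgroups, equal to $R_0$ for $\tau\ge\tau_0$, with $f_{0*}H_\tau\subset H_{\tau+1}$. Put $S_\tau=S(H_\tau,\tau)$, and assume that $T$ is bounded below or that the $S_\tau$ exhaust $\Omega$. Let $T'\subset T$ be a set of indices for which $(H_\tau,H_{\tau+1})$ is exact. Let $E$ be the union of $\{u_0\ge\tau_0\}$ and a closed subsurface, possibly empty, that misses every $S_\tau$. Then the maps $F:\Omega\to\Omega$ that are homotopic to $f_0$ relative to $E$ and satisfy
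$$F(S_\tau)\subset S_{\tau+1}\ \ (\tau\in T),\qquad F(\del S_\tau)\subset\del S_{\tau+1}\ \ (\tau\in T')$$
form a weakly contractible space.
\end{lemma}

\proof
The maps homotopic to $f_0$ relative to $E$ correspond to the $f_{0*}$-equivariant maps $\widetilde F$ of $\widetilde\Omega$ that equal $\widetilde f_0$ over $E$. The first condition says that $\widetilde F(g\widetilde S_\tau)\subset f_{0*}(g)\widetilde S_{\tau+1}$ for all $g\in\Gamma$. This prescription is consistent because $f_{0*}H_\tau\subset H_{\tau+1}$. The second condition says that each boundary line $\ell$ of $g\widetilde S_\tau$ maps into the line over $\del S_{\tau+1}$ that is preserved by the image of the stabilizer of $\ell$. By exactness and (W1), there is exactly one such line, and it lies in the boundary of $f_{0*}(g)\widetilde S_{\tau+1}$.

The $S_\tau$ are strictly nested, so the sets in which a given point is required to land are nested. The smallest of them is a line, a lift of a domain, or all of $\widetilde\Omega$, and so is contractible. Over $E$, the map $\widetilde f_0$ meets the requirements. Triangulate $\Omega$ compatibly with $E$ and the $S_\tau$. We can then construct an equivariant map cell by cell, and we can likewise extend any family of such maps from $\del B\times\widetilde\Omega$ to $B\times\widetilde\Omega$.
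\qed

\bigskip\section{Polynomials with prescribed chains}\label{sec:realization}

This section is devoted to the following realization theorem.

\begin{prop}\label{prop:realization}
For every system $\xi=(H_\tau)_{\tau\in T}$, the set $U(\xi)$ is weakly contractible.
\end{prop}

Choose $\tau_0\in T$ with $\tau_0\ge\tau_*$ and $H_{\tau_0}=R_0$, and put $S_\tau=S(H_\tau,\tau)$. A polynomial in $U(\xi)$ has connected level sets at and above $\tau_0$, so it lies in $O_T$. In fact $U(\xi)$ is a union of components of the preimage of $O_T$ in $\tS$.

\subsection{Models}
We call the components of the sets $\del S_\tau$ {\em seams}. They cut $\Omega$ into compact planar {\em pieces}, each having one outer seam and at least one inner seam. By exactness and (W2), $f_0$ maps a seam at level $\tau$, up to homotopy, to the $k$th power of a seam at level $\tau+1$, where $k\ge1$. We call $k$ the {\em degree} of the seam. The degree of a piece is that of its outer seam. Seams have degree one as soon as $H_\tau\supset R_1$, so all but finitely many pieces outside $S_{\tau_0}$ have degree one.

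\begin{lemma}\label{lem:model}
There is a map $F_0$, homotopic to $f_0$ relative to $S_{\tau_0}$, that maps each seam to a seam one level higher by a smooth covering, maps each piece smoothly into a piece, and maps each piece of degree one diffeomorphically onto a piece.
\end{lemma}

\proof
Take $F$ from Lemma \ref{lem:maps} with $T'=T$. In its construction we may choose $F$ to be a smooth covering on each seam. Let $P$ be a piece outside $S_{\tau_0}$, with outer seam $\gamma$ and with inner seams $\gamma_i$ at level $\tau$. Let $P'$ be the piece whose outer seam is $\delta=F(\gamma)$. By (W2), each $F(\gamma_i)$ lies inside $\delta$, so it is an inner seam of $P'$.

We know that $F(P)\subset S_{\tau+1}$. Join each hole of $S_{\tau+1}$ outside $\delta$ to $\infty$ by disjoint rays in $S_{\tau+1}$ that avoid $\delta$. The complement $N$ of these rays in $S_{\tau+1}$ deformation retracts to $P'$. Make $F|P$ transverse to the rays. Their preimage is then a union of Jordan curves in the interior of $P$, each with null-homotopic image. By (W1), these curves enclose no point of $K$, so they bound disks in $P$. Enlarge the outermost of these disks slightly. Their boundaries map to loops in $N$ that are trivial in $\Omega$, hence in $N$. We may therefore redefine $F$ on the disks so that $F(P)\subset N$, and then retract $N$ to $P'$. Since $\Omega$ is aspherical, the homotopy class of $F|P$ relative to $\del P$ has not changed. Finally, smooth $F$ on $P$.

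If $P$ has degree one, then (W2) shows that $F:\del P\to\del P'$ is a homeomorphism. So $F|P$ has degree one and induces a surjection, hence an isomorphism, between free groups of the same finite rank. By Nielsen's theorem \cite[Theorem 13.1]{He}, it is homotopic relative to $\del P$ to a diffeomorphism.
\qed

\medskip
Let $\cC$ be the space of maps $F$ that agree with $F_0$ on $S_{\tau_0}$, on the seams and on the pieces of degree one, and that map each of the finitely many other pieces smoothly into the same piece as $F_0$, in the same homotopy class relative to the boundary. We use the $C^1$ topology on each piece. Pieces are aspherical and have nonempty boundary, so $\cC$ is weakly contractible.

\subsection{Adapted homeomorphisms}
Let $(f,m)\in U(\xi)$. A homeomorphism $\psi:\Omega\to X(f)$ is {\em adapted} if it induces $m$, equals $\phi_f^{-1}\phi_0$ on $S_{\tau_0}$, maps $S_\tau$ onto $\{u_f\ge\tau\}$ for every $\tau\in T$, and satisfies
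\begin{equation}\label{eq:adapted}
\widetilde f\circ\widetilde\psi=\widetilde\psi\circ\widetilde F_0\quad\text{on all lifts of seams.}
\end{equation}

\begin{lemma}\label{lem:adapted}
Adapted homeomorphisms exist, and on each piece they are unique up to isotopy relative to the boundary. For a continuous family $(f_z,m_z)$ in $U(\xi)$, parametrized by a compact polyhedron, they can be chosen so that $z\mapsto\psi_z^{-1}f_z\psi_z$ is a continuous map to $\cC$.
\end{lemma}

\proof
Begin with a homeomorphism inducing $m$, and isotope it to be $\phi_f^{-1}\phi_0$ on $S_{\tau_0}$. Descend through the levels of $T$. At each level, Lemma \ref{lem:domains}(1) allows us to arrange that $\psi(S_\tau)=\{u_f\ge\tau\}$, by an isotopy inside the holes of the preceding level.

Let $\ell$ be a lifted seam at level $\tau$. The lines $\widetilde f\widetilde\psi(\ell)$ and $\widetilde\psi\widetilde F_0(\ell)$ both lie at level $\tau+1$. They are preserved by the same nontrivial element, because $f_*m=mf_{0*}$, so they coincide. The map $\widetilde f$ is a homeomorphism on $\widetilde\psi(\ell)$. Hence \eqref{eq:adapted} determines $\widetilde\psi|\ell$ from the values of $\widetilde\psi$ at level $\tau+1$. The values so determined are equivariant and preserve orientation, so they can be attained by an isotopy in a collar of the seam. The construction stabilizes on compact sets and gives an adapted homeomorphism.

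The lifts of any two adapted homeomorphisms agree on all lifted seams. On each piece the two are therefore homotopic, hence isotopic, relative to the boundary \cite{Ep}.

In a family, the images of a piece form a smooth bundle, and the boundary values vary continuously. The diffeomorphisms with given boundary values in a given isotopy class form a contractible space \cite{ES}. So on the finitely many pieces of degree greater than one outside $S_{\tau_0}$, we can choose diffeomorphisms $\psi_z$ depending continuously on $z$. On a piece of degree one, define $\psi_z$ inductively by $\widetilde f_z\widetilde\psi_z=\widetilde\psi_z\widetilde F_0$. By \eqref{eq:adapted}, the map $\psi_z^{-1}f_z\psi_z$ belongs to $\cC$.
\qed

\subsection{Arc systems}
From now on we consider only the pieces below level $\tau_0+1$. For such a piece $P$ and for $F\in\cC$, choose $n\ge0$ with $F^n(P)\subset\phi_0^{-1}(A)$, and put
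$$\theta_P=\arg\phi_0\circ F^n:P\to\R/2\pi\Z.$$
Say that $F$ is {\em transverse} to an angle $\theta$ if $\theta$ is a regular value of every $\theta_P$. It is enough to check the finitely many pieces of degree greater than one. So transversality is an open condition, and by Sard's theorem it holds for almost every $\theta$.

If $F$ is transverse to $\theta$, then $\theta_P^{-1}(\theta)$ consists of arcs and closed curves. We discard the closed curves. The function $\theta_P$ is an increasing covering on each seam, independent of $F$. By orientation, each arc therefore joins an inner seam to the outer seam, and every seam meets an arc. The homotopy classes of these arcs relative to their endpoints, in all the pieces, form the {\em arc system} of $F$ at $\theta$. It is constant along any path of maps transverse to $\theta$.

Now let $(f,m)\in U(\xi)$, and suppose that no critical position has argument $\theta$. The functions $\arg\phi_ff^n\psi$, with $\psi$ adapted, define an arc system in the same way. By Lemma \ref{lem:adapted}, it is independent of $\psi$ and locally constant. Let $V(\theta,\alpha)$ be the set of such $(f,m)$ with arc system $\alpha$. When $F=\psi^{-1}f\psi$ lies in $\cC$, the point $(f,m)$ belongs to $V(\theta,\alpha)$ exactly when $F$ is transverse to $\theta$ with arc system $\alpha$.

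Fix $F\in\cC$ and a nonempty finite set $\Theta$ of angles to which $F$ is transverse, with arc systems $\alpha_\theta$. Put
$$V=\bigcap_{\theta\in\Theta}V(\theta,\alpha_\theta).$$
The levels in $T$ and the angles in $\Theta$ cut $A$ into rectangles. Call a polynomial in $O_T$ {\em balanced} if each critical position is the center of a rectangle.

\begin{lemma}\label{lem:balanced}
The set $V$ contains exactly one balanced marked polynomial.
\end{lemma}

\proof
{\em Existence.} In a piece $P$, the arcs for all $\theta\in\Theta$ are disjoint. With $\del P$ they form a connected graph, which cuts $P$ into disks; we call these faces. In $S_{\tau_0}$ the faces are the rectangles. Choose a center in every other face.

For $P$ outside $S_{\tau_0}$, the map $F$ sends each arc of $P$ into an arc of the image piece, with endpoints going to endpoints. Replace it on each arc by a homeomorphism. At each vertex of the graph, the two boundary edges and the arc now map to the corresponding three edges at the image vertex, in the same cyclic order. So the boundary of each face maps to the boundary of a face by an orientation-preserving covering. Extend over the faces by coning from the centers, and keep $f_0$ on $S_{\tau_0}$. The result is a proper branched covering $F':\Omega\to\Omega$ of degree $d$. It is branched only at centers, and it maps the centers outside $S_{\tau_0}$ to centers. Since pieces are aspherical, $F'$ is homotopic to $F$ relative to the seams.

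Pull back the complex structure of $\inte S_{\tau_0}$ by the iterates of $F'$. This makes $\Omega$ a planar Riemann surface on which $F'$ is holomorphic. Let $\psi:\Omega\to\C$ be a conformal embedding, normalized by $\psi\phi_0^{-1}(w)=w+O(1/w)$. Choose a level at and below which all seams have degree one, and take a collar just inside each seam of that level. The iterated preimages of these collars map to them conformally, so \S\ref{subsec:rigid} applies to $\psi(\Omega)$. Hence $\psi F'\psi^{-1}$ extends to a monic, centered polynomial $f$, with $X(f)=\psi(\Omega)$ and $\phi_f=\phi_0\psi^{-1}$. It is injective on each hole of degree one, so it has no critical points in $J(f)$. The homeomorphism $\psi$ induces a marking $m$ and is adapted to it, and $(f,m)$ is a balanced point of $V$.

{\em Uniqueness.} Let $(f,m)$ and $(f',m')$ be balanced points of $V$, with adapted homeomorphisms $\psi$ and $\psi'$. On a piece $P$, consider the branched coverings
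$$\beta=\phi_ff^n\psi,\qquad\beta'=\phi_{f'}(f')^n\psi'$$
of a subannulus of $A$. They agree on $\del P$, and they determine two systems of disjoint arcs that are homotopic relative to their endpoints. After an isotopy of $\psi'$ relative to $\del P$ \cite{Ep}, the arcs coincide and $\beta=\beta'$ on them. On a face, both maps are coverings of the same rectangle, branched at most over its center, and they agree on the boundary. So they differ by a homeomorphism of the face that fixes its boundary, and we may arrange that $\beta=\beta'$ on $P$.

Doing this on all the pieces makes $\psi'\psi^{-1}:X(f)\to X(f')$ conformal. By \S\ref{subsec:rigid} it is affine. It equals $\phi_{f'}^{-1}\phi_f=z+O(1/z)$ near $\infty$, so it is the identity. Therefore $f=f'$ and $m=m'$.
\qed

\begin{lemma}\label{lem:cells}
The set $V$ is weakly contractible.
\end{lemma}

\proof
Let $O\subset O_T$ be the open set on which no critical position has argument in $\Theta$. Then $V$ is a union of components of the preimage of $O$ in $\tS$, and it is nonempty by Lemma \ref{lem:balanced}. Given a map $\del B\to V$, deform it by lifting the homotopy $s_\lambda$ of Lemma \ref{lem:surgery}, using family (a). The deformation stays in $V$.

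Along the deformation the critical levels stay bounded. As $\lambda\to0$, the polynomials therefore accumulate on a compact subset of $\cS_d$, and this subset consists of balanced polynomials. Cover it by finitely many balls in $O$ with distinct balanced centers. For small $\lambda$, the deformed sphere lies in the union of the lifts of these balls. A lifted ball that meets $V$ is contained in $V$, so its center is the unique balanced point of $V$. Thus the deformed sphere lies in a single ball in $V$, where it contracts.
\qed

\subsection{Proof of Proposition \ref{prop:realization}}
Lemma \ref{lem:balanced}, applied to $F_0$, shows that $U(\xi)$ is nonempty. Let $\varphi:\del B\to U(\xi)$ be continuous. Lemma \ref{lem:adapted} gives a family $F_z\in\cC$ for $z\in\del B$, and we extend it over $B$. Each point of $B$ has a connected neighborhood on which the maps $F_z$ are transverse to a common angle. So we can cover $B$ by finitely many subpolyhedra $B_i$, on each of which $F_z$ is transverse to an angle $\theta_i$ with a constant arc system $\alpha_i$. Then $\varphi(B_i\cap\del B)\subset V(\theta_i,\alpha_i)$. If several $B_i$ share a point $z$, then Lemma \ref{lem:cells}, applied to $F_z$, shows that the intersection of the corresponding sets $V(\theta_i,\alpha_i)$ is weakly contractible. By Lemma \ref{lem:extend}, $\varphi$ extends to $B$.
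\qed

\bigskip\section{Filling spheres}\label{sec:filling}

In this section we prove Theorem \ref{thm:marked} and deduce Theorems \ref{thm:aspherical} and \ref{thm:monodromy}. We begin with the observation that continuous maps produce exact pairs.

\subsection{Preimages under continuous maps}
Consider connected open sets $W\subset\Omega$ that contain a neighborhood of $\infty$ and whose closure misses $K$. Write $\Gamma(W)$ for the image of $\pi_1W$ in $\Gamma$.

\begin{lemma}\label{lem:preimage}
Let $F:\Omega\to\Omega$ be continuous, equal to $f_0$ near $K$ and near $\infty$, and homotopic to $f_0$ relative to a neighborhood of $\infty$. Let $W'$ be a set as above, and let $W$ be the unbounded component of $F^{-1}(W')$. Then $\Gamma(W)$ and $\Gamma(W')$ are geometric, and they form an exact pair.
\end{lemma}

\proof
The set $W$ is of the same kind as $W'$. Exhaust it by connected subsurfaces $C$, each the complement in $\C$ of finitely many disjoint smooth open disks. Let $C^+$ be the domain obtained by filling in those disks that miss $K$; then $\Gamma(C^+)$ is the image of $\pi_1C$. These groups increase and lie in some $R_N$, so they stabilize by Lemma \ref{lem:domains}(1). Thus $\Gamma(W)=\Gamma(C^+)$ for all large $C$, and we use only such $C$. The same applies to $W'$. Clearly $f_{0*}\Gamma(W)\subset\Gamma(W')$.

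Choose such a subsurface $C_1\subset W'$. Since $W$ is relatively closed in $F^{-1}(W')$, the set $W\cap F^{-1}(C_1)$ is closed in $\C$. Choose $C\subset W$ containing this set in its interior. Then choose $C_2\subset W'$ containing $C_1\cup F(C)$ in its interior.

Let $\gamma$ be a boundary curve of $C^+$. Its image lies in $C_2\setminus C_1$, hence in one complementary disk $D$ of $C_1$. By (W1), $D$ meets $K$. The nested domains $C_1^+\subset C_2^+$ have the same group, so $\overline D\cap C_2^+$ is an annulus adjacent to a boundary curve of $C_2^+$. Hence $F\circ\gamma$ is homotopic within $C_2^+$ to a power of that curve. Every peripheral element of $\Gamma(W)$ is represented by a power of some $\gamma$, joined to the base point by a path in $C$. Since $F(C)\subset C_2^+$, its image is peripheral.
\qed

\subsection{Proof of Theorem \ref{thm:marked}}
The space $\tS$ is a nonempty covering of a manifold, so it suffices to extend every map $\varphi:\del B\to\tS$ over $B$. Write $H_\tau(s)=H_\tau(\varphi(s))$ for $s\in\del B$.

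\medskip\noindent{\em Step 1: contracting the filtrations.}
The image of $\varphi$ is covered by finitely many sets $U(v)$, with $v$ a chain. So there are numbers $a$ and $\tau_0\ge\max(a,\tau_*)$ such that, for all $s$,
$$H_\tau(s)\supset R_1\ \text{ for }\tau\le a,\qquad H_\tau(s)=R_0\ \text{ for }\tau\ge\tau_0.$$
By Lemma \ref{lem:pullback}, $H_\tau(s)\supset R_{\lfloor a-\tau\rfloor}$ for all $\tau$. Put $\tau_1=a-4$. All the groups $H_{\tau_1}(s)$ lie in a single $R_N$, so we can choose $b\ge a$ with $H_\tau(s)\subset R_{\lfloor b-\tau\rfloor}$ for all $s$ and all $\tau\ge\tau_1$.

Let $c:[0,1]\to[a,b]$ be continuous, equal to $a$ on $[0,1/3]$ and to $b$ on $[2/3,1]$. For $z\in B$ and $\tau\ge\tau_1$, define
$$L_\tau(z)=H_\tau(z/|z|)\cap R_{\lfloor c(|z|)-\tau\rfloor}.$$
This equals $H_\tau(z/|z|)$ for $|z|\ge2/3$. It equals $R_{\lfloor a-\tau\rfloor}$ for $|z|\le1/3$, which also defines it at $z=0$. By Lemma \ref{lem:domains}(2), the groups $L_\tau(z)$ are geometric. They decrease with $\tau$, equal $R_0$ for $\tau\ge\tau_0$, and satisfy
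$$f_{0*}L_\tau(z)\subset L_{\tau+1}(z),\qquad L_\tau(z)\supset R_1\ \text{ for }\tau\le\tau_1+3.$$
The pairs $(L_\tau,L_{\tau+1})$ need not be exact.

For each $z$, the groups $L_\tau$ of phase $t$ are constant near $z$ for all but finitely many phases $t$. So we can cover $B$ by finitely many subpolyhedra $B_i$, with phases $t_i$, such that $L_\tau(z)=L^i_\tau$ is constant on $B_i$ for $\tau\in t_i+\Z$, $\tau\ge\tau_1$. Call $i$ {\em outer} if $B_i$ meets $\del B$. We may arrange that each outer $B_i$ lies in $\{|z|>2/3\}$, and that there is a chain $v_i$ of phase $t_i$ with
\begin{equation}\label{eq:outer}
\varphi(z/|z|)\in U(v_i)\quad\text{for all }z\in B_i.
\end{equation}
In that case the $L^i_\tau$ are the terms of $v_i$ with $\tau\ge\tau_1$. The outer $B_i$ cover a neighborhood of $\del B$.

\medskip\noindent{\em Step 2: a family of continuous maps.}
Put $S^i_\tau=S(L^i_\tau,\tau)$. Choose $\tau_2$ regular for $f_0$, and so low that $\{u_0\le\tau_2\}$ misses all of these domains. Let $E=\{u_0\ge\tau_0\}\cup\{u_0\le\tau_2\}$. Let $\mathcal F_i$ be the set of maps $F$, homotopic to $f_0$ relative to $E$, that satisfy for all $\tau\in t_i+\Z$ with $\tau\ge\tau_1$
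$$F(S^i_\tau)\subset S^i_{\tau+1},\qquad\text{and also}\quad F(\del S^i_\tau)\subset\del S^i_{\tau+1}\ \text{ if $i$ is outer.}$$
If several $B_i$ share a point $z$, the groups involved all belong to the family $L_\tau(z)$. By Lemma \ref{lem:maps}, the intersection of the corresponding $\mathcal F_i$ is weakly contractible. Lemma \ref{lem:extend} now gives a continuous family $F_z$, $z\in B$, with $F_z\in\mathcal F_i$ for $z\in B_i$.

\medskip\noindent{\em Step 3: recovering chains.}
For $z\in B$ and $\sigma\in\R$, choose $n\ge0$ with $\sigma+n\ge\tau_0$, and let $W_\sigma(z)$ be the unbounded component of
$$\{x\in\Omega:\ u_0(F_z^n(x))>\sigma+n\}.$$
Since $F_z=f_0$ on $\{u_0\ge\tau_0\}$, this set does not depend on $n$. It decreases with $\sigma$, and it is the unbounded component of $F_z^{-1}(W_{\sigma+1}(z))$. Put $M_\sigma(z)=\Gamma(W_\sigma(z))$. By Lemma \ref{lem:preimage}, the pairs $(M_\sigma(z),M_{\sigma+1}(z))$ are exact, and $M_\sigma(z)=R_0$ for $\sigma\ge\tau_0$.

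Let $z\in B_i$, and let $\tau\in t_i+\Z$ with $\tau\ge\tau_1$. For large $n$, the map $F_z^n$ sends the connected set $S^i_\tau$ into $\{u_0\ge\tau+n\}$. Hence
\begin{equation}\label{eq:lower}
L^i_\tau\subset M_\sigma(z)\quad\text{for }\sigma<\tau.
\end{equation}
If $i$ is outer, $F^n_z$ also sends $\del S^i_\tau$ into $\{u_0=\tau+n\}$. For $\sigma>\tau$, the connected set $W_\sigma(z)$ then misses $\del S^i_\tau$, so
\begin{equation}\label{eq:upper}
M_\sigma(z)\subset L^i_\tau\quad\text{for }\sigma>\tau.
\end{equation}

By \eqref{eq:lower}, $M_\sigma(z)\supset R_1$ for $\sigma\le\tau_1+2$. So for every phase, the groups $M_\sigma(z)$ form a chain, and $M_\sigma(z)=M_{\sigma+1}(z)^*$ for $\sigma\le\tau_1+2$. For fixed $z$, these chains are pairwise compatible.

If $z$ lies in an outer $B_i$, then $v_i$ is compatible with each of these chains whose phase differs from $t_i$. Indeed, it suffices to compare terms with $|\sigma-\tau|<1$. For $\tau\ge\tau_1$, the required inclusions are \eqref{eq:lower} and \eqref{eq:upper}. For $\tau<\tau_1$ they follow by descending induction, since both terms are obtained from the preceding ones by the monotone operation $*$.

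Finally, we check local constancy. The function $G_{f_0}\circ F_z^n$ is continuous in $z$, uniformly on $\Omega$. So, given $z$, $\sigma$ and $\eps>0$, we have
$$M_{\sigma+\eps}(z)\subset M_\sigma(z')\subset M_{\sigma-\eps}(z)$$
for all $z'$ near $z$. By Lemma \ref{lem:domains}(1), the function $\sigma\mapsto M_\sigma(z)$ has only finitely many jumps in a bounded interval. Each of our chains is determined by its terms with $\tau_1\le\sigma\le\tau_0$. It follows that, for all but finitely many phases, the entire chain $(M_\sigma(z'))$ is constant for $z'$ near $z$.

\medskip\noindent{\em Step 4: returning to polynomials.}
Keep the outer $B_i$ with their chains $v_i$. Cover the rest of $B$ by finitely many subpolyhedra that miss $\del B$, on each of which the chain $(M_\sigma(z))$ of some phase, different from all the $t_i$, is constant. Whenever several members of this new cover share a point, their chains are pairwise compatible: for two outer members this follows from \eqref{eq:outer}, and otherwise from Step 3. The chains therefore form a system $\xi$, and the intersection of the corresponding sets $U(v)$ is $U(\xi)$. This set is weakly contractible by Proposition \ref{prop:realization}. By \eqref{eq:outer} and Lemma \ref{lem:extend}, $\varphi$ extends to a map $B\to\tS$.
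\qed

\subsection{Proof of Theorems \ref{thm:aspherical} and \ref{thm:monodromy}}
By Theorem \ref{thm:marked}, $\tS$ is the universal cover of $\cS_d$, it is contractible, and its deck group is $\Pi_d$. The resulting isomorphism $\pi_1(\cS_d,f_0)\to\Pi_d$ is the monodromy, by the definition of the topology on $\tS$.

Suppose that an element of $\Pi_d$ is trivial in the mapping class group of $\C\setminus K$. It acts on $\Gamma$ as an inner automorphism that fixes the generator $g$ of $R_0$, hence as conjugation by some $g^j$. Since $f_{0*}g=g^d$, commuting with $f_{0*}$ forces $g^{j(d-1)}$ to centralize $f_{0*}\Gamma$. This subgroup of the free group $\Gamma$ is nonabelian, because $f_0:\Delta_1\setminus K\to\Delta\setminus K$ is a homeomorphism. So $j=0$.
\qed

\bigskip\section{Fibers and the simplicial complex}

In this section we prove Theorems \ref{thm:fibers} and \ref{thm:complex}. The {\em filtration} of a marked polynomial is the family $(H_\tau(f,m))_{\tau\in\R}$. It jumps exactly at the critical values of $u_f$. Modulo $\Z$, these are the critical levels of $f$.

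\subsection{Prescribing the heights}
Let $\xi$ be a system with index set $T$. Since $U(\xi)$ is connected, the number of critical levels in each component of $\R\setminus T$ is constant on $U(\xi)$. Let $\Lambda$ be a periodic set with exactly one point in each such component, and let $Y(\xi,\Lambda)$ be the set of points of $U(\xi)$ whose critical levels all lie in $\Lambda$. All its points have the same filtration, which is determined by $\xi$ and $\Lambda$.

\begin{lemma}\label{lem:fiber}
The set $Y(\xi,\Lambda)$ is weakly contractible, and it is a connected component of a fiber of $\cG$ in $\tS$.
\end{lemma}

\proof
By the count of critical levels, $Y=Y(\xi,\Lambda)$ equals $U(\xi)\cap\cG^{-1}(h)$ for a single vector $h$. The fiber $C$ of $\cG$ over $h$ in $\cP_d$ lies in $O_T$, so $Y$ is open and closed in the preimage of $C$. On the space of polynomials with labeled critical points, the positive critical heights are real analytic \cite[\S2.2]{DP1}. Hence $C$ is compact and subanalytic. By \cite{Har}, it is a finite complex and a strong deformation retract of a neighborhood $N\subset O_T$.

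Consider any map $B\to U(\xi)$. Deform it by lifting $s_\lambda$, using family (b) of \S\ref{subsec:surgery} with apex levels in $\Lambda$. Points of $Y$ stay in $Y$, and the critical heights tend to $h$ uniformly as $\lambda\to0$. Since $\cG$ is proper, the image lies over $N$ for small $\lambda$. Lifting the retraction of $N$ then deforms it into $Y$. By Proposition \ref{prop:realization}, $U(\xi)$ is nonempty and every sphere in $Y$ bounds a ball in $U(\xi)$. So $Y$ is nonempty and every sphere in $Y$ bounds a ball in $Y$.
\qed

\subsection{Proof of Theorem \ref{thm:fibers}}
Choose $f\in Q$ and a marking $m$. Let $\Lambda$ consist of the integer translates of the critical levels of $f$, let $T$ be the set of midpoints of its complementary intervals, and let $\xi$ be the restriction of the filtration of $(f,m)$ to $T$. By Lemma \ref{lem:fiber}, the component of the preimage of $Q$ through $(f,m)$ is $Y(\xi,\Lambda)$, and it is weakly contractible. It is therefore the universal cover of the finite complex $Q$. So $Q$ is aspherical, and $\pi_1(Q)$ is the stabilizer of this component in $\Pi_d$.
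\qed

\medskip
The proof also shows that {\em two marked polynomials lie in the same component of a fiber of $\cG$ if and only if they have the same filtration.}

\subsection{The space of filtrations}
Let $\tT$ be the set of filtrations of marked polynomials. The distance between two filtrations $H$ and $H'$ is the minimum of $1$ and
$$\inf\{\eps>0:\ H_{\tau+\eps}\subset H'_\tau\subset H_{\tau-\eps}\text{ for all }\tau\}.$$
Let $p:\tS\to\tT$ be the natural map. For a system $\xi$, let $\overline U(\xi)$ be the set of filtrations that have no jump in $T$ and agree there with $\xi$. This set is open, and $p^{-1}\overline U(\xi)=U(\xi)$. Taking $T$ with small gaps shows that $p$ is continuous and that $\cG$ descends to a continuous map on $\tT$.

\begin{lemma}\label{lem:filtrations}
The space $\tT$ is weakly contractible.
\end{lemma}

\proof
Each $\overline U(\xi)$ is contractible. Indeed, move the jumps in each component of $\R\setminus T$ linearly toward its midpoint. The resulting families are filtrations of marked polynomials by Lemma \ref{lem:fiber}, and the motion is continuous and ends at a single filtration. The sets $\overline U(\xi)$ form an open cover that is closed under nonempty finite intersections. By Proposition \ref{prop:realization}, $p$ is a weak homotopy equivalence over each of them. A map with this property is a weak homotopy equivalence \cite[Theorem 6]{McC}, so Theorem \ref{thm:marked} applies.
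\qed

\subsection{Proof of Theorem \ref{thm:complex}}
Stretching is a quasiconformal conjugacy that multiplies $G_f$ by a constant, so it acts on $\tT$ by translating the index $\tau$. Let $\P\tT$ be the quotient. The highest critical level gives a splitting $\tT\simeq\P\tT\times\R$, so $\P\tT$ is weakly contractible.

We now define the simplicial structure. A {\em vertex} is a chain modulo translation. The jumps of a filtration cut $\R/\Z$ into $N$ intervals, where $1\le N\le d-1$, and $N=d-1$ for generic heights. Each interval determines a vertex, to which we assign the length of the interval as its weight. Different intervals give different vertices: if $\sigma<\tau$ and $H_{\sigma+n}=H_{\tau+n}$ for all $n$, then there is no jump in $(\sigma,\tau]+\Z$.

Two distinct vertices can be interleaved in at most one way. To see this, index them by $\Z$, and suppose that both $H'_n$ and $H'_{n+j}$, with $j\ge1$, lie between $H_{n+1}$ and $H_n$ for every $n$. Then
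$$H_{n+1}\subset H'_{n+j}\subset H'_{n+1}\subset H_{n+1},$$
so the vertices coincide. It follows that a point of $\P\tT$ is determined by its vertices and weights. By Lemma \ref{lem:fiber}, all nonnegative weights with sum $1$ on the same vertices occur. Thus $\P\tT$ is a simplicial complex of dimension $d-2$.

If two filtrations are within distance $\eps$, their weights differ by at most $2\eps$. Conversely, if their weights differ by at most a small $\eps$, they share all vertices of weight greater than $\eps$, interleaved in the same way. After a translation, monotonicity then puts them within distance $O(d\eps)$. So $\P\tT$ carries the metric topology of a simplicial complex, which has the same homotopy type as the weak topology \cite{Do}. Hence $\P\tT$ is contractible.

The group $\widehat\Pi_d$ consists of all lifts to $\tS$ of the conjugations by rotations $r(z)=\zeta z$, with $\zeta^{d-1}=1$. Suppose that such a lift sends $(f,m)$ to $(rfr^{-1},m')$. Define $r_*$ by moving the base point along a fixed arc at infinity. The automorphism $(m')^{-1}r_*m$ of $\Gamma$ is locally constant on $\tS$, hence constant, and it carries the filtration of $(f,m)$ to that of its image. So $\widehat\Pi_d$ acts on $\tT$ by isometries and on $\P\tT$ simplicially.

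The fibers of $p$ are the components of the fibers of $\cG$, and they are contractible. This gives the description of the stabilizers. It also gives a continuous bijection
$$\cS\cT_d^*\to\tT/\widehat\Pi_d,$$
where $\cS\cT_d^*$ is the shift locus in $\cT_d^*$. Distinct filtrations with the same critical heights are a definite distance apart, so the orbits are closed and the target is a metric space. The bijection is proper, because its composition with $\cG$ is proper, and so it is a homeomorphism. Passing to the quotient by stretching identifies $\P\tT/\widehat\Pi_d$ with $\P\cS\cT_d^*$.
\qed

\bigskip\bigskip
\begin{thebibliography}{DMc}

\bibitem[AB]{AB} L.~Ahlfors and L.~Bers. Riemann's mapping theorem for variable metrics. {\em Ann. of Math.} {\bf 72}(1960), 385--404.

\bibitem[BDK]{BDK} P.~Blanchard, R.~L. Devaney, and L.~Keen. The dynamics of complex polynomials and automorphisms of the shift. {\em Invent. Math.} {\bf 104}(1991), 545--580.

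\bibitem[BH1]{BH1} B.~Branner and J.~H. Hubbard. The iteration of cubic polynomials, I. {\em Acta Math.} {\bf 160}(1988), 143--206.

\bibitem[BH2]{BH2} B.~Branner and J.~H. Hubbard. The iteration of cubic polynomials, II. {\em Acta Math.} {\bf 169}(1992), 229--325.

\bibitem[Ca1]{Ca1} D.~Calegari. Sausages and butcher paper. arXiv:2105.11265.

\bibitem[Ca2]{Ca2} D.~Calegari. Sausages. {\em Proc. Int. Cong. Math. 2022}, Vol.~4, 2484--2503. arXiv:2108.12653.

\bibitem[DM]{DM} L.~DeMarco and C.~McMullen. Trees and the dynamics of polynomials. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 41}(2008), 337--383.

\bibitem[DP1]{DP1} L.~DeMarco and K.~Pilgrim. Critical heights on the moduli space of polynomials. {\em Adv. Math.} {\bf 226}(2011), 350--372. arXiv:0912.0505.

\bibitem[DP2]{DP2} L.~DeMarco and K.~Pilgrim. Polynomial basins of infinity. {\em Geom. Funct. Anal.} {\bf 21}(2011), 920--950.

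\bibitem[DP3]{DP3} L.~DeMarco and K.~Pilgrim. The classification of polynomial basins of infinity. arXiv:1107.1091.

\bibitem[DMc]{DMc} M.~Dougherty and J.~McCammond. Geometric combinatorics of polynomials II: polynomials and cell structures. arXiv:2410.03047.

\bibitem[Do]{Do} C.~H. Dowker. Topology of metric complexes. {\em Amer. J. Math.} {\bf 74}(1952), 555--577.

\bibitem[ES]{ES} C.~J. Earle and A.~Schatz. Teichm\"uller theory for surfaces with boundary. {\em J. Differential Geom.} {\bf 4}(1970), 169--185.

\bibitem[Ep]{Ep} D.~B.~A. Epstein. Curves on 2-manifolds and isotopies. {\em Acta Math.} {\bf 115}(1966), 83--107.

\bibitem[Hae]{Hae} T.~Haettel. Lattices, injective metrics and the $K(\pi,1)$ conjecture. arXiv:2109.07891.

\bibitem[Har]{Har} R.~M. Hardt. Triangulation of subanalytic sets and proper light subanalytic maps. {\em Invent. Math.} {\bf 38}(1977), 207--217.

\bibitem[Hat]{Hat} A.~Hatcher. The cyclic cycle complex of a surface. arXiv:0806.0326.

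\bibitem[HN]{HN} Y.~M. He and H.~Nie. On a metric view of the polynomial shift locus. arXiv:2311.11399.

\bibitem[He]{He} J.~Hempel. {\em 3-Manifolds}. Ann. of Math. Studies 86, Princeton Univ. Press, 1976.

\bibitem[McC]{McC} M.~C. McCord. Singular homology groups and homotopy groups of finite topological spaces. {\em Duke Math. J.} {\bf 33}(1966), 465--474.

\bibitem[McM]{McM} C.~T. McMullen. {\em Complex dynamics and renormalization}. Ann. of Math. Studies 135, Princeton Univ. Press, 1994.

\bibitem[PS]{PS} P.~Przytycki and J.~Schultens. Contractibility of the Kakimizu complex and symmetric Seifert surfaces. {\em Trans. Amer. Math. Soc.} {\bf 364}(2012), 1489--1508.

\bibitem[ST]{ST} D.~Sullivan and W.~Thurston. Extending holomorphic motions. {\em Acta Math.} {\bf 157}(1986), 243--257.

\bibitem[T+]{T+} W.~Thurston, H.~Baik, Y.~Gao, J.~Hubbard, K.~Lindsey, L.~Tan, and D.~Thurston. Degree-$d$-invariant laminations. In {\em What's next? The mathematical legacy of William P. Thurston}, Ann. of Math. Studies 205, Princeton Univ. Press, 2020.

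\bibitem[W]{W} J.~B. Wagoner. Markov partitions and $K_2$. {\em Inst. Hautes \'Etudes Sci. Publ. Math.} {\bf 65}(1987), 91--129.

\end{thebibliography}

\end{document}
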